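\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\swapnumbers
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{aproposition}[subsection]{Proposition}
\newtheorem{alemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newcommand{\para}[1]{\par\medskip\refstepcounter{subsection}%
\noindent{\bf\thesubsection\ #1.}\ }
\newcommand{\spara}[1]{\par\medskip\refstepcounter{subsubsection}%
\noindent{\bf\thesubsubsection\ #1.}\ }

\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Z}{\mathbb Z}
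\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\sH}{\mathscr H}
\newcommand{\oH}{\overline{\mathscr H}}
\newcommand{\oM}{\overline{\mathscr M}}
\newcommand{\bg}{{\boldsymbol\gamma}}

\begin{document}

\begin{center}
{\bf\Large Irreducible components of Hurwitz stacks at bad primes}

\bigskip
{\em Claude. Autonomous unpublished manuscript}
\end{center}

{\def\thefootnote{}\footnotetext{Keywords: irreducible components,
Hurwitz stacks, admissible covers, Schur multiplier.}}

\begin{abstract}
Let $G$ be a finite group and $p$ a prime, which may divide $|G|$.
We determine the irreducible components of the stack of tame $G$-covers
of curves of large genus in characteristic $p$, when $G$ has cyclic
Sylow $p$-subgroups modulo a $p$-solvable normal subgroup. They are
classified by the prime-to-$p$ part of the Schur multiplier. The main
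step, valid for every finite group, is an algebraic substitute for the
mapping class group argument that finds a trivial handle. As an
application, we compute the functor of irreducible components of the
stack of \'etale $G$-covers at primes dividing $|G|$.
\end{abstract}

\section{Introduction}

\para{Motivation}
Fix a finite group $G$. Over $\Z[1/|G|]$, the stack of $G$-covers of
curves has a smooth compactification, so all its geometric fibres have
the same irreducible components. This argument goes back to Deligne and
Mumford \cite{DM}. In the language of Romagny \cite{Ro}, it says that
the functor of irreducible components is finite \'etale. Over
$\mathbb C$, the components are known when the base curve has large
genus. Dunfield and Thurston \cite{DT}, building on Livingston
\cite{Li}, showed that for \'etale covers they correspond to the
elements of the Schur multiplier $H_2(G,\Z)$. Catanese, L\"onne and
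Perroni \cite{CLP} treated branched covers.

At a prime $p$ dividing $|G|$, the stack of tame covers is still smooth,
and its functor of components is still an \'etale algebraic space
\cite[2.5.2]{Ro}. But covers can now degenerate to inseparable maps, and
a component in characteristic $0$ might disappear or break into several
pieces modulo $p$. In this article we determine what happens in large
genus, for a class of groups containing all those of order not divisible
by $p^2$.

\para{Components in characteristic $p$}\label{intro:class}
We say that $G$ is {\em of class $(C_p)$} if it has a $p$-solvable
normal subgroup $N$ such that $G/N$ embeds in a product of finite groups
with cyclic Sylow $p$-subgroups. Examples are the groups with cyclic
Sylow $p$-subgroups, the $p$-solvable groups, the groups $S_d$ and $A_d$
for $d<2p$ and, if $p$ is odd, all subgroups of
$\mathrm{GL}_2(\Z/m)$ for all $m$.

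Our main result (Theorem~\ref{main}) is the following. {\em If $G$ is of
class $(C_p)$ and $g$ is large, the geometric irreducible components of
the stack of connected \'etale $G$-covers of curves of genus $g$ in
characteristic $p$ are in bijection with the prime-to-$p$ part of
$H_2(G,\Z)$.} The theorem also covers tame covers with prescribed
ramification. For instance, for $p\ge5$ and $g$ large, the \'etale
$\mathrm{SL}_2(\F_p)$-covers in characteristic $p$ form one irreducible
family, and the $\mathrm{PSL}_2(\F_p)$-covers form two.

\para{Handles}
The central problem is to show that every component of large genus
contains a cover with a trivial handle. Over $\mathbb C$ one does this
with explicit mapping classes. These are not available here, since they
need not preserve the set of covers with good reduction.

We replace them by two observations. First, the stack of covers of a
line with $n$ marked points has at most exponentially many components,
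whereas there are $n!$ relabellings of the points. So many relabellings
preserve a given component. This allows us to cut a degenerate curve and
reglue it, within the same component, so that it contains a necklace of
identical beads. Second, such a necklace is a cyclic cover of a nodal
cubic. The monodromy of elliptic curves moves it to a cyclic cover which
is ramified at the node, and there Abhyankar's lemma kills the local
monodromy of the $G$-cover. Both observations hold for all $G$ and $p$
(Theorem~\ref{tree}). The hypothesis $(C_p)$ is used only to reach a
suitable degenerate cover in each component.

\para{Application: components over the integers}
Let $\sH_g(G)$ be the $\Z$-stack of connected \'etale $G$-covers of
smooth curves of genus $g$. Let $D$ be the product of the primes $p$ for
which $G$ is not of class $(C_p)$. For large $g$ we obtain
(Corollary~\ref{overZ})
$$
\Irr\bigl(\sH_g(G)/\Z[1/D]\bigr)\simeq
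\coprod_C\Spec\Z\bigl[\zeta_{|C|},1/(D|C|)\bigr],
$$
where $C$ runs through the cyclic subgroups of $H_2(G,\Z)$. Thus no
component breaks up, and a component disappears modulo $p$ exactly when
$p$ divides the order of its homology class.

\para{Remarks}
At bad primes, the abelian case is governed by the monodromy of ordinary
Jacobians \cite{Ek}. For simply branched covers of the line, Fulton's
irreducibility theorem \cite{Fu} was extended to small characteristics
by Christ, He and Tyomkin \cite{CHT}. The reduction of Hurwitz spaces is
studied for certain four-point covers in \cite{BW}, and for covers of
degree $p$ in \cite{Hi}. We know of no earlier classification in large
genus for a non-abelian simple group of order divisible by $p$.

The degeneration result that we need is proved in the appendix. It is an
equal characteristic counterpart of the analysis of stable reduction by
Raynaud \cite{Ra}, Wewers \cite{We} and Obus \cite{Ob}, whose ideas it
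uses. Bouw and Osserman \cite{BO} proved it for certain four-point
covers of degree $p$. It is false for general groups \cite{Bo}, and we
do not know whether Theorem~\ref{main} holds without the hypothesis
$(C_p)$. Our lower bound on the genus is not effective.

\para{Notation}
The field $k$ is algebraically closed of characteristic $p>0$, with a
fixed compatible system of primitive roots of unity $\zeta_m$,
$p\nmid m$. An element of $G$ is {\em $p$-regular} if its order is prime
to $p$. We write $M(G)$ for the prime-to-$p$ part of $H_2(G,\Z)$. The
letter $R$ denotes a complete discrete valuation ring containing $k$,
with algebraically closed residue field and fraction field $K$. We
freely replace $K$ by a finite extension.

\tableofcontents

\section{Handles}

After recalling admissible covers and the monoid of their components, we
state two existence theorems for handles in \ref{statements}. They are
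proved in \ref{prooftree} and \ref{proofsurj}.

\subsection{Definitions and preliminary remarks}

\begin{definition}
Let $\bg=(\gamma_1,\dots,\gamma_n)$ be a possibly empty sequence of
$p$-regular elements, of orders $m_1,\dots,m_n$. An {\em admissible
cover of type $\bg$} consists of a stable pointed curve
$(X,x_1,\dots,x_n)$, a possibly disconnected nodal $G$-curve $Y$ with
quotient $X$, and points $y_i\in Y$ above the $x_i$, such that:
\begin{enumerate}
\item[(i)] $Y\to X$ is a torsor away from the nodes and the $x_i$;
\item[(ii)] the nodes of $Y$ are the points above the nodes of $X$, and
the stabilizer of each is cyclic of order prime to $p$, acting on the
two branches by inverse faithful characters;
\item[(iii)] the stabilizer of $y_i$ is generated by $\gamma_i$, which
acts on the tangent line by $\zeta_{m_i}$.
\end{enumerate}
A node of $X$ is {\em unramified} if $G$ acts freely above it. A
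{\em handle} is an unramified non-separating node. We write
$\oH_g(\bg)$ for the $k$-stack of admissible covers with $X$ of genus
$g$, and $\sH_g(\bg)$ for the open substack where $Y$ is smooth and
connected.
\end{definition}

\spara{Standard facts}\label{facts}
An admissible cover is a $G$-torsor on the tame twisted curve $[Y/G]$.
The following facts are therefore proved as in \cite{ACV} and
\cite{SGA1}, although $\oH_g(\bg)$ need not be proper.

\smallskip\noindent
(1) {\em Deformations.} The stack $\oH_g(\bg)$ is smooth of finite type,
and the nodes can be smoothed independently. Over the locus of smooth
curves it is \'etale over $\mathscr M_{g,n}$, with at most
$|G|^{2g+2n}$ points in each geometric fibre. So its connected
components are irreducible, each of them dominates $\oM_{g,n}$, and
there are at most $|G|^{2g+2n}$ of them.

\smallskip\noindent
(2) {\em Gluing.} Two marked points $y,y'$ of types $\gamma,\gamma^{-1}$
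can be glued, by identifying $\sigma y$ with $\sigma y'$ for all
$\sigma\in G$. This defines morphisms between the stacks $\oH$.

\smallskip\noindent
(3) {\em Specialization.} In a family of admissible covers, the number
of connected components of $Y$ is locally constant. For a tame twisted
curve over $R$, the fundamental group of the geometric generic fibre
surjects onto that of the special fibre.

\smallskip\noindent
(4) {\em Reduction.} Let $X$ be a stable pointed curve over $R$ with
smooth generic fibre, and let $Y_K\to X_K$ be a cover of type $\bg$.
After extending $K$, the normalization of $X$ in $Y_K$ has reduced
special fibre. The inertia groups of the components of this fibre are
then $p$-groups, unchanged by further extension. We call them the
{\em vertical inertia groups}. They are trivial if and only if the
normalization is an admissible cover. At smooth points this follows from
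purity and Abhyankar's lemma. At a node, the complete local ring
$\kappa[[x,y,t]]/(xy-t^e)$ is the ring of $\mu_e$-invariants of a
regular ring, so the connected \'etale covers of its punctured spectrum
are Kummer covers of degree prime to $p$.

\smallskip
We shall also use that any point of a component is the specialization of
the generic point along a suitable $\Spec R$ \cite[7.1.7]{EGA}.

\spara{The monoid of components}
As in the theory of Conway and Parker (see \cite{FV}), components can be
multiplied. For $g\ge1$ put
$$
\Pi_g(\bg)=\pi_0\bigl(\oH_g(\bg,1)\bigr),\qquad
\Pi(\bg)=\coprod_g\Pi_g(\bg).
$$
The additional marked point $y_0$, of type $1$, is the {\em base point}.
Let $\Pi$ be $\Pi(\emptyset)$ with a unit adjoined in genus $0$. To
multiply $a\in\Pi(\bg)$ by $b\in\Pi$, glue their base points to the
points $(1,0)$ and $(1,1)$ of the trivial cover $G\times\PP^1$, and take
$(1,\infty)$ as the new base point. Since $\oM_{0,4}$ is connected,
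$\Pi$ is a commutative monoid acting on $\Pi(\bg)$.

The group $G$ acts on these sets by translating the base point. The
{\em monodromy group} $G_a$ is the stabilizer of the connected component
of $Y$ containing $y_0$. We have $G_{ab}=\langle G_a,G_b\rangle$. Let
$\Pi^\circ_g(\bg)$ be the set of $a\in\Pi_g(\bg)$ with $G_a=G$.

For $\gamma\in G$, let $u_\gamma\in\Pi$ be the class of the torsor on
the nodal cubic obtained from $G\times\PP^1$ by identifying
$(\sigma,0)$ with $(\sigma\gamma,\infty)$, with base point $(1,1)$. Its
monodromy group is $\langle\gamma\rangle$. We put $u=u_1$.

\begin{lemma}\label{rules}
\begin{enumerate}
\item[(i)] The group $G_a$ fixes $a$, and
$\Pi_g^\circ(\bg)=\pi_0(\sH_g(\bg))$ for $g\ge2$.
\item[(ii)] If $g\ge2$ and $a\in\Pi_g(\bg)$ contains a cover with a
handle, then $a=a'u_\gamma$ for some $\gamma\in G$, where $a'$ is the
class obtained by normalizing the handle.
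\item[(iii)] If $\gamma\in G_a$, then $au_\gamma=au$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y\to X$ be a smooth cover of class $c$, and let $Y^0$ be the
component containing $y_0$. Moving $y_0$ in $Y^0$ gives (i).

Fix $\gamma\in G$. The covers obtained by gluing $y\in Y^0$ to
$y'\in\gamma Y^0$, where $y$ and $y'$ lie above distinct unmarked points
of $X$, form an irreducible family. Letting $y$ tend to $y_0$ and $y'$
to $\gamma y_0$, we see that their class is $cu_\gamma$. The family
depends only on $\gamma G_c$, which gives (iii). After smoothing its
other nodes, any cover with a handle belongs to such a family. This
gives (ii).
\end{proof}

\subsection{Existence of handles: statements}\label{statements}

A stable pointed curve is {\em totally degenerate} if each component of
its normalization is a line with three special points.

\begin{definition}
Let $h\ge2$. A {\em tree of $h$ cubics} is a one-pointed stable curve
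obtained from a totally degenerate curve of genus $0$ with $h+1$ marked
points, by attaching nodal cubics at $h$ of these points. A curve
{\em contains} such a tree if the tree is a subcurve, attached to the
rest by its marked point.
\end{definition}

\begin{theorem}\label{tree}
For every finite group $G$ and every $p$, there is an integer $h_0$ with
the following property. Let $Y\to X$ be an admissible $G$-cover such
that $X$ contains a tree of $h_0$ cubics. Then the component of
$\oH_g(\bg)$ containing $Y\to X$ contains a cover with a handle.
\end{theorem}

\begin{theorem}\label{surj}
Let $G$ be of class $(C_p)$ and fix $\bg$. For all large $g$,
multiplication by $u$ is a surjection $\Pi_{g-1}(\bg)\to\Pi_g(\bg)$.
\end{theorem}

\subsection{Handles on a tree of cubics: proof}\label{prooftree}

In this subsection $G$ is arbitrary. A {\em bead} is a cover of the
three-pointed line of some type $(\gamma,\gamma^{-1},\eta)$. There are
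finitely many beads up to isomorphism, and all are defined over $k$.
Given a bead $b$, take copies of it indexed by $\Z/N$, and glue the
first point of each copy to the second point of the next. We call the
resulting point $b^{(N)}$ of $\oH_1(\eta,\dots,\eta)$ a {\em necklace}.
Its base curve is an $N$-gon.

\begin{lemma}\label{necklace}
For every bead $b$, there is $N\ge1$ such that the component of
$b^{(N)}$ contains a cover with a handle.
\end{lemma}

\begin{proof}
Let $m$ be the order of $\gamma$. The cover $b^{(1)}$ lies over a nodal
cubic. Deform it over $R=k[[q]]$ to a cover $Y\to E$ with smooth generic
fibre, so that $E_K$ is a Tate curve. Put
$\Z'=\prod_{\ell\ne p}\Z_\ell$. The prime-to-$p$ fundamental group $T$
of $E_{\bar K}$ has a $\Z'$-basis $(\alpha,\beta)$, where $\alpha$
generates the inertia at the node and $\beta$ goes once around the loop
of the dual graph.

Let $\mathscr B$ be the locus of smooth curves in the component of
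$\oH_1(\eta)$ containing $b^{(1)}$. The geometric monodromy group of
$\mathscr M_{1,1}$ on $T$ is $\mathrm{SL}_2(\Z')$ \cite{Ig}. Since
$\mathscr B\to\mathscr M_{1,1}$ is \'etale of finite type, the monodromy
group of $\mathscr B$ is an open subgroup. It therefore contains the
transvection
$$
\alpha\mapsto\alpha+N_0\beta,\qquad\beta\mapsto\beta
$$
for some positive integer $N_0$ prime to $p$. Put $N=mN_0$, and define
surjections $\phi_0,\phi_1:T\to\Z/N$ by
$$
\phi_0(\alpha)=0,\qquad\phi_1(\alpha)=N_0,\qquad
\phi_0(\beta)=\phi_1(\beta)=1 .
$$

Let $\mathscr B_N\to\mathscr B$ be the finite \'etale cover classifying
connected $\Z/N$-torsors on the elliptic curve, trivialized at the
origin. Pulling back the $G$-cover to the torsor defines a morphism
$\mathscr B_N\to\oH_1(\eta,\dots,\eta)$, the $N$ marked points being
those above the origin. By the choice of $N_0$, the points $\phi_0$ and
$\phi_1$ lie in the same component of $\mathscr B_N$. So it is enough to
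compute the reductions of their images.

The torsor defined by $\phi_0$ extends to an \'etale cover of $E$ with
special fibre the $N$-gon. The pullback of $Y$ to it reduces to
$b^{(N)}$.

The torsor defined by $\phi_1$ extends to an admissible $\Z/N$-cover of
$E$. Its special fibre is an $N_0$-gon, ramified to order $m$ at the
nodes. By \ref{facts}(4), its normalized fibre product with $Y$ is an
admissible cover of $E$ with group $G\times\Z/N$. The stabilizer of a
node is generated by an element both of whose coordinates have order
$m$, so it meets $G\times\{0\}$ trivially. Hence the pullback of $Y$
reduces to a $G$-cover of the $N_0$-gon in which every node is a handle.
\end{proof}

The next lemma rests on a classical argument of Bochert.

\begin{lemma}\label{bochert}
Let $C\ge1$ and $r\ge3$. If $m$ is large, every subgroup
$\Lambda\subset S_m$ of index at most $C^m$ contains the alternating
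group of some subset with $r$ elements.
\end{lemma}

\begin{proof}
First let $\Lambda'\subset\Sym(J)$ be a subgroup without $3$-cycles.
Choose $\Delta\subset J$ of maximal cardinality such that
$\Lambda'\cap\Sym(\Delta)=1$. Suppose that $|\Delta|<|J|/2$. Then some
$\sigma\ne1$ in $\Lambda'$ is supported in $J\setminus\Delta$. Let $j$
be a point moved by $\sigma$. Some $\tau\ne1$ in $\Lambda'$ is supported
in $\Delta\cup\{j\}$, and it must move $j$. The supports of $\sigma$ and
$\tau$ meet in exactly one point, so their commutator is a $3$-cycle, a
contradiction. Thus $\Lambda'$ has index at least
$|\Delta|!\ge\lceil|J|/2\rceil!$.

The $3$-cycles of $\Lambda$ generate a subgroup which is the product of
the alternating groups of its orbits. Suppose that all these orbits have
fewer than $r$ elements, and let $J$ contain one point of each. Then
$|J|\ge m/r$, and $\Lambda\cap\Sym(J)$ has no $3$-cycle and has index at
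most $C^m$ in $\Sym(J)$. So $\lceil m/2r\rceil!\le C^m$, which is false
for large $m$.
\end{proof}

\spara{Proof of \ref{tree}}
Let $\nu$ be the number of beads, and suppose that $X$ contains a tree
of $h$ cubics. Detach the tree and normalize the nodes of its cubics.
This gives a stable curve of genus $0$ with $2h+1$ marked points. The
$i$-th cubic has become a line $L_i$ carrying two of them, $x_i^+$ and
$x_i^-$. Choose a point of $Y$ above each node of $X$. The restriction
of $Y$ then defines a point $t$ of a stack
$$
\mathscr T=\oH_0(\eta_0,\delta_1,\delta_1^{-1},\dots,
\delta_h,\delta_h^{-1}),
$$
and its restriction to each $L_i$ is a bead. Gluing $x_i^+$ to $x_i^-$
and attaching the rest of the cover defines a morphism
$f:\mathscr T\to\oH_g(\bg)$, and $f(t)$ is the given cover.

There is a set $I$ of at least $h/\nu$ indices whose beads are all
isomorphic to one bead $b$. The points $x_i^-$ with $i\in I$ have the
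same type. So $\Sym(I)$ acts on $\mathscr T$ by relabelling these points
and their chosen preimages. Let $\Lambda$ be the stabilizer of the
component of $t$. By \ref{facts}(1), its index is at most
$$
|G|^{2(2h+1)}\le\bigl(|G|^{6\nu}\bigr)^{|I|}.
$$
Let $N$ be given by Lemma~\ref{necklace} for $b$. It is bounded in terms
of $G$ and $p$. So if $h$ is large in terms of $G$ and $p$,
Lemma~\ref{bochert} shows that $\Lambda$ contains an alternating group
on $N+2$ letters. In particular it contains a permutation $\sigma$
having a cycle of length $N$.

The cover $f(\sigma t)$ lies in the same component as $f(t)$. In it, the
lines $L_i$ indexed by this cycle form an $N$-gon, on which the cover is
$b^{(N)}$. The $N$-gon meets the rest of the curve only at the third
points of the beads. Hence $f(\sigma t)$ is the image of $b^{(N)}$ under
a gluing morphism $\oH_1(\eta,\dots,\eta)\to\oH_g(\bg)$. A handle
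remains a handle under gluing, so Lemma~\ref{necklace} finishes the
proof. \qed

\subsection{Handles in large genus: proof}\label{proofsurj}

We now prove Theorem~\ref{surj}. It is enough to show that for large
$g$, every $a\in\Pi_g(\bg)$ contains a cover with a handle. Indeed, for
$g$ still larger, Lemma~\ref{rules}(ii) then gives
$a=a'u_{\delta_1}\cdots u_{\delta_r}$ with $r>\log_2|G|$. Some
$\delta_i$ lies in the group generated by the preceding ones, and by
Lemma~\ref{rules}(iii) we can replace $u_{\delta_i}$ by $u$.

We use induction on the order of the normal subgroup $N$ of
\ref{intro:class}.

\spara{The case $N=1$}
For large $g$ there is a totally degenerate curve in $\oM_{g,n+1}$
containing a tree of $h_0$ cubics. Choose a stable curve $X/R$ with this
special fibre, such that $\Spec K$ maps to the generic point of
$\oM_{g,n+1}$. By \ref{facts}(1), the component $a$ contains a cover
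$Y_K\to X_K$.

The group $G$ embeds in a product of quotients $G_i$ with cyclic Sylow
$p$-subgroups. By Proposition~\ref{degeneration}, the vertical inertia
groups of $Y_K$ have trivial image in each $G_i$, so they are trivial.
Thus $Y_K$ has admissible reduction, and Theorem~\ref{tree} applies to
this reduction.

\medskip
If $N\ne1$, let $V\subset N$ be a minimal normal subgroup of $G$. Either
$V$ has order prime to $p$, or it is an elementary abelian $p$-group. By
induction the theorem holds for $H=G/V$. Write $\Pi^H_g$ for the set of
components of based $H$-covers whose type is the image of $\bg$. The
operation $Y\mapsto Y/V$ sends $a$ to some $\bar a\in\Pi^H_g$. On the
loci of smooth curves it is \'etale, so $a$ dominates $\bar a$.

\spara{The case where $V$ has order prime to $p$}
Let $h_0$ be the integer attached to $G$ by Theorem~\ref{tree}. For
large $g$ we have $\bar a=cu^{h_0}$. So $\bar a$ contains a cover of a
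curve containing a tree of $h_0$ cubics. Specialize the generic point of
$\bar a$ to this cover, along some $\Spec R$. The generic fibre lifts to
a $G$-cover in $a$. Its vertical inertia groups are $p$-groups contained
in $V$, hence trivial. We conclude again by Theorem~\ref{tree}.

\spara{The case where $V$ is an elementary abelian $p$-group}
Put $v=\dim_{\F_p}V$. Let $Z\to X$ be a based $H$-cover with unramified
nodes. Put $\mathcal X=[Z/H]$, and let $\rho:\pi\to H$ be the
corresponding homomorphism, where $\pi=\pi_1(\mathcal X)$. A tame
$V$-cover of $Z$ is \'etale. So, forgetting the points $y_1,\dots,y_n$,
the based $G$-covers above $Z$ are the lifts of $\rho$ to $G$. If lifts
exist, they form a torsor under the group of cocycles $Z^1(\pi,V)$.

Suppose that $X$ is smooth. Regard $V$ as a local system on
$\mathcal X$, and put $\mathcal V=V\otimes\cO_{\mathcal X}$. Consider
the Artin--Schreier sequence
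$$
0\to V\to\mathcal V\xrightarrow{F-1}\mathcal V\to0 .
$$
The map $F-1$ is surjective on the finite-dimensional spaces
$H^i(\mathcal X,\mathcal V)$. Therefore $H^2(\mathcal X,V)=0$ and
$\dim H^1(\mathcal X,V)\le h^1(\mathcal V)$. Since $H^2(\pi,V)$ injects
into $H^2(\mathcal X,V)$, lifts exist. The direct image of $\mathcal V$
on $X$ has rank $v$ and degree at least $-nv$, and $h^0(\mathcal V)\le v$.
Riemann--Roch gives $h^1(\mathcal V)\le(g+n)v$, whence
$$
\dim Z^1(\pi,V)\le(g+n+1)v .
$$
For $c\in\Pi_g^H$, let $e(c)\ge0$ be the difference between the two
sides at the geometric generic point of $c$.

Attach a nodal cubic with the trivial cover to the generic cover of $c$.
We get a cover $Z_0$ of class $cu$, whose fundamental group is the free
product of $\pi$ and $\widehat\Z$. So $Z_0$ has lifts, and has $p^v$
times as many as the generic cover of $c$. Specialize the generic point
of $cu$ to $Z_0$. By \ref{facts}(3), the lifts of $Z_0$ inject into the
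lifts of the geometric generic fibre. Hence $e(cu)\le e(c)$. If equality
holds, every lift of the generic fibre specializes to a lift of $Z_0$,
and such a lift has a handle.

By induction there is $g_1$ such that every element of $\Pi^H_g$, for
$g\ge g_1$, has the form $c_1u^{g-g_1}$ with $c_1$ in the finite set
$\Pi^H_{g_1}$. Each of the sequences $e(c_1u^j)$ is eventually constant.
So for large $g$ we have $\bar a=cu$ with $e(cu)=e(c)$. The component
$a$ contains a lift of the generic cover of $\bar a$, and therefore a
cover with a handle. This completes the proof of
Theorem~\ref{surj}. \qed

\section{Classification of the components}

We first classify components up to the addition of handles. This can be
done for every finite group, by transfer to the Sylow subgroups.

\subsection{Definitions}

\begin{definition}
Two elements $a,b\in\Pi(\bg)$ are {\em stably equivalent} if $ae=be'$,
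where $e$ and $e'$ are products of elements $u_\gamma$. The quotient set
is $A(\bg)$. The commutative monoid $A=A(\emptyset)$, written
additively, acts on it.
\end{definition}

\spara{Remarks}\label{additive}
(1) The element $e=\prod_{\gamma\in G}u_\gamma$ is $G$-invariant and has
monodromy group $G$. For $\sigma\in G$, Lemma~\ref{rules}(i) gives
$(\sigma a)e=\sigma(ae)=ae$. So the stable class does not depend on the
base point. Every admissible cover $Y$ thus has a class $[Y]$, which is
constant in connected families.

\smallskip\noindent
(2) By Lemma~\ref{rules}(ii), normalizing a handle does not change the
class. Consequently, if a cover $Y_1$ of type $\bg$ and a cover $Y_2$ of
empty type are joined by one or more unramified nodes, the result has
class $[Y_1]+[Y_2]$.

\smallskip\noindent
(3) A $G$-torsor on any proper nodal curve has a class in $A$: contract
the unstable rational components, and add over the connected components.
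This class is constant in families. By (2), it equals the class of the
pullback to the normalization. Trivial torsors have class $0$, because
$\oM_{g,1}$ is connected.

\spara{The Schur invariant}
Let $\mu$ be the group of roots of unity in $k$. A $G$-torsor $Y$ on a
proper nodal curve $X$ gives a map
$$
H^2(G,\mu)\longrightarrow H^2(X,\mu)
\xrightarrow{\ \deg\ }\Q/\Z .
$$
The choice of the $\zeta_m$ identifies $\Hom(H^2(G,\mu),\Q/\Z)$ with
$M(G)$, so we obtain an element $s(Y)\in M(G)$. It is constant in
families, additive over irreducible components, and zero on rational
curves. It therefore defines a homomorphism $s:A\to M(G)$. Let
$S\subset G$ be a subgroup. Induction of torsors corresponds to the
natural map $M(S)\to M(G)$. The invariant of the $S$-torsor $Y\to Y/S$
is the transfer of $s(Y)$.

\subsection{Stable classification}

The following lemma is an elementary instance of the passage from
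algebraic equivalence to deformations of stable maps, studied in general
by Koll\'ar and Tian \cite{KT}.

\begin{lemma}\label{transfer}
Let $Y$ be a $G$-torsor on a smooth connected proper curve $X$, and let
$f:X'\to X$ be finite \'etale of degree $d$. Then $[f^*Y]=d\,[Y]$.
\end{lemma}

\begin{proof}
Write the algebra of rational functions on $X'$ as $k(X)[T]/(F_1)$, with
$F_1$ monic and separable. Let $F_0\in k[T]$ be monic and separable of
degree $d$, and put $F_t=(1-t)F_0+tF_1$. Over an algebraic closure of
$k(t)$, this polynomial defines a smooth curve $X''$ with a finite map
to $X$.

Let $i\in\{0,1\}$. By semistable reduction for maps, $X''$ has a nodal
model mapping to $X_R$, over a ring $R$ lying above $t=i$. The
discriminant of $F_t$ is a unit at the generic point of the special
fibre of $X_R$. So the model is finite \'etale over this point, with
fibre defined by $F_i$. The non-contracted components of its special
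fibre thus have normalization $X'$ if $i=1$, and $d$ copies of $X$ if
$i=0$. On the contracted components the pullback of $Y$ is trivial. By
\ref{additive}(3), both $[f^*Y]$ and $d[Y]$ equal the class of the
pullback of $Y$ to $X''$.
\end{proof}

\begin{proposition}\label{stable}
For every finite group $G$, the map $s:A\to M(G)$ is an isomorphism.
\end{proposition}

\begin{proof}
Suppose first that $p\nmid|G|$. Then the stacks of admissible covers are
smooth and proper over $W(k)$ \cite{ACV}. Their geometric fibres have
the same components \cite[3.2.5]{Ro}, compatibly with products and with
$s$. Over $\mathbb C$ the assertion is Livingston's theorem (\cite{Li},
\cite[\S6]{DT}): two surjections from closed oriented surface groups
onto $G$ become equivalent after adding trivial handles if and only if
they have the same class in $H_2(G,\Z)$, and every class occurs.

Suppose next that $G$ is a $p$-group. A smooth curve of genus $g$ has
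$p$-rank at most $g$, so it has at most $|G|^g$ based $G$-torsors. A
rational curve with $g$ nodes has exactly $|G|^g$. By \ref{facts}(3),
every torsor on the generic curve specializes to one of these. So $A=0$.

Now let $G$ be arbitrary. Lemma~\ref{transfer} with $X'=Y$ gives
$|G|\,[Y]=0$, so $A$ is a group. Suppose that $s(Y)=0$, and let $S$ be a
Sylow subgroup of $G$ for any prime. The $S$-torsor $Y\to Y/S$ has
invariant $0$, so its class is $0$ by the two cases above. The induced
$G$-torsor is the pullback of $Y$ to $Y/S$. By Lemma~\ref{transfer} we
get $[G:S]\,[Y]=0$. These indices have no common factor, so $[Y]=0$.
Finally, $s$ is surjective because $M(G)$ is generated by the images of
the groups $M(S)$.
\end{proof}

\begin{proposition}\label{ramified}
For every finite group $G$, the set $A(\bg)$ is non-empty if and only if
$\gamma_1\cdots\gamma_n\in[G,G]$. It is then a torsor under $A$.
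\end{proposition}

\begin{proof}
We may assume $n\ge1$. Let $d\ge3$ be a multiple of the orders of the
$\gamma_i$. By a {\em cyclic line} we mean a cover of a pointed line
induced from a connected $\langle\gamma_i\rangle$-cover, with all marked
points of type $\gamma_i^{\pm1}$. It degenerates along with the pointed
line, and a node is unramified when the product of the types on one side
is $1$.

Let $a$ and $b$ be covers of type $\bg$. For each $i$, take a cyclic
line with one point of type $\gamma_i$ and $d+1$ points of type
$\gamma_i^{-1}$. Glue one copy of $a$ and $d$ copies of $b$ to the
latter points. This gives a cover of type $\bg$. On each line, let the
$d$ points glued to the copies of $b$ come together. The new nodes are
unramified, so by \ref{additive}(2) the class of our cover lies in
$[a]+A$. If instead we bring together the points glued to $a$ and to
$d-1$ of the copies of $b$, we find that it lies in $[b]+A$. So $A$ acts
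transitively.

Gluing $d-1$ copies of $b$ to cyclic lines with $d$ points of type
$\gamma_i^{-1}$, we obtain a cover $\bar b$ of type
$\bg^{-1}=(\gamma_1^{-1},\dots,\gamma_n^{-1})$. Gluing with $\bar b$ is
an $A$-equivariant map $A(\bg)\to A$. So $A$ acts freely.

Call an unordered sequence {\em realizable} if it is the type of a
cover. Realizable sequences are stable under concatenation, under
inversion as just shown, and under deletion of a pair
$(\delta,\delta^{-1})$ by gluing. Such a pair is itself realizable. It
follows that sequences modulo realizable sequences form an abelian group
$B$, and that a sequence is realizable exactly when it vanishes in $B$.
The relation in the tame fundamental group shows that the product
defines a homomorphism $B\to G/[G,G]$. We must prove that it is
injective.

The class of $(\gamma)$ in $B$ is invariant under conjugation, since we
can change the marked point of $Y$. It is additive on every subgroup of
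order prime to $p$, since for such a subgroup all three-point covers
exist in characteristic $p$. So $B$ is a torsion group without
$p$-torsion, and for $\ell\ne p$ its $\ell$-primary part is a quotient
of a Sylow $\ell$-subgroup $S$. By the focal subgroup theorem,
$S\cap[G,G]$ is generated by the elements $\delta^{-1}\delta'$ with
$\delta,\delta'\in S$ conjugate in $G$. These vanish in $B$, which
proves injectivity.
\end{proof}

\subsection{Components in large genus}

\begin{theorem}\label{main}
Let $G$ be a finite group of class $(C_p)$, and let
$\bg=(\gamma_1,\dots,\gamma_n)$ be a sequence of $p$-regular elements.
The following holds for all large $g$.
\begin{enumerate}
\item[(i)] The stack $\sH_g(\bg)$ is non-empty if and only if
$\gamma_1\cdots\gamma_n\in[G,G]$. Its irreducible components then form a
torsor under $M(G)$.
\item[(ii)] If $n=0$, the Schur invariant is a bijection from the set of
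irreducible components onto $M(G)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Multiplication by $u$ preserves monodromy groups. So by
Theorem~\ref{surj}, the maps
$u:\Pi_{g-1}^\circ(\bg)\to\Pi_g^\circ(\bg)$ are eventually surjective.
The sets being finite, these maps are eventually bijective. By
Lemma~\ref{rules}(iii), two stably equivalent elements of
$\Pi_g^\circ(\bg)$ become equal after multiplication by a power of $u$.
Every stable class has a representative with monodromy group $G$,
obtained by multiplying by $\prod u_\gamma$. Hence
$\Pi^\circ_g(\bg)\to A(\bg)$ is bijective for large $g$. We conclude by
Lemma~\ref{rules}(i) and Propositions \ref{stable} and \ref{ramified}.
\end{proof}

\subsection{Example: \'etale covers over the integers}

The stack $\sH_g(G)$ of connected \'etale $G$-covers of smooth curves of
genus $g$ is smooth and of finite type over $\Z$. By \cite[2.5.2]{Ro},
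its functor of open irreducible components is an \'etale algebraic
space, whose formation commutes with base change.

\begin{corollary}\label{overZ}
Let $G$ be a finite group, and let $D$ be the product of the primes $p$
for which $G$ is not of class $(C_p)$. For all large $g$, the functor
$\Irr(\sH_g(G)/\Z[1/D])$ is represented by the disjoint union of the
schemes $\Spec\Z[\zeta_{|C|},1/(D|C|)]$, where $C$ runs through the
cyclic subgroups of $H_2(G,\Z)$.
\end{corollary}

\begin{proof}
Regard the functor as an \'etale sheaf $\mathscr E$. By \cite{DT}, for
large $g$ its geometric generic stalk is $H_2(G,\Z)$. By the definition
of the Schur invariant, the Galois group acts through the inverse of the
cyclotomic character. So the generic fibre of $\mathscr E$ is
$\coprod_C\Spec\Q(\zeta_{|C|})$. Over $\Z[1/|G|]$ the sheaf $\mathscr E$
is locally constant. We take $g$ large enough for Theorem~\ref{main} to
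hold at the finitely many other primes $p\nmid D$.

Lift a cover of a curve $X/\bar\F_p$ to the Witt vectors. The
prime-to-$p$ part of the invariant of the generic fibre is the invariant
of the special fibre. Its $p$-part is zero, since
$H^2(X,\Z/p^r)=0$ for all $r$ and proper base change applies. By
Theorem~\ref{main}, the stalk of $\mathscr E$ at $p$ therefore injects
into the generic stalk, with image the elements of order prime to $p$.
So $\mathscr E$ is the subsheaf of the direct image of its generic fibre
which has these stalks. This is the sheaf in the statement.
\end{proof}

\spara{Examples}
(1) If $G$ is solvable, then $D=1$. If $G\subset\mathrm{GL}_2(\Z/m)$,
then $D$ divides $2$. Indeed, the map
$G\to\prod_{\ell\mid m}\mathrm{PGL}_2(\F_\ell)$ has solvable kernel, and
the Sylow subgroups of odd order of $\mathrm{PGL}_2(\F_\ell)$ are
cyclic.

\smallskip\noindent
(2) Let $4\le d<2p$. In characteristic $p$ and large genus, the \'etale
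covers of degree $d$ with monodromy group $S_d$ form exactly two
irreducible families.

\smallskip\noindent
(3) Let $G$ be of class $(C_p)$, fix a large $g$, and let $q$ run
through the powers of $p$. The components defined over $\F_q$ are those
whose invariant is killed by $q-1$. Counting objects with weight
$1/|\mathrm{Aut}|$, the Lang--Weil estimate gives
$$
\#\sH_g(G)(\F_q)=\bigl|H_2(G,\Z)[q-1]\bigr|\,q^{3g-3}+O(q^{3g-7/2}).
$$

\appendix

\section{Covers of totally degenerate curves}

\begin{aproposition}\label{degeneration}
Let $G$ have cyclic Sylow $p$-subgroups. Let $X/R$ be a stable pointed
curve with smooth generic fibre and totally degenerate special fibre.
Then every tame $G$-cover $Y_K\to X_K$, unramified outside the marked
points, has admissible reduction over a finite extension of $K$.
\end{aproposition}

We measure inseparability by a function on the Berkovich curve, and show
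that this function cannot have a positive maximum. We use the structure
theory of Berkovich curves and their finite morphisms, for which see
\cite{CTT}.

Extend scalars to an algebraically closed, spherically complete field
$\Omega$ with value group $\mathbb R_{>0}$. Every point of
$X^{\rm an}$ then has type $1$ or $2$. At a point $x$ of type $2$, the
residue field of $\mathcal H(x)$ is the function field of a smooth
proper curve $C_x$, whose closed points are the directions at $x$. Let
$\Sigma$ be the skeleton of $X$, including the rays to the marked
points. A {\em disc direction} at $x$ is a direction leading into a
component of $X^{\rm an}\setminus\{x\}$ which is an open disc without
marked points. By hypothesis, every $C_x$ is a line, and all but at most
three directions at $x$ are disc directions.

\para{Witt vectors}
We recall the refined Swan conductor of Kato \cite{Ka} in the form that
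we need. Let $z$ be a point of type $2$ of a curve, and put
$L=\mathcal H(z)$. Choose $T\in L$ with $|T|=1$ whose reduction is a
separating variable. The formula $|f\,dT|=|f|$ defines a norm on
differentials, independent of $T$. For a Witt vector
$a=(a_0,\dots,a_{r-1})\in W_r(L)$, put
$$
|a|=\max_i|a_i|^{p^{r-1-i}},\qquad
Da=\sum_i a_i^{p^{r-1-i}-1}\,da_i .
$$
The first function is ultrametric for the addition of Witt vectors, and
$|Fa|=|a|^p$. The map $D$ is additive, $DF=0$, and $|Da|\le|a|$. We call
$a$ {\em reduced} if $|Da|>\max(1,|a|^{1/p})$. These notions are
unchanged by unramified extensions of $L$.

\begin{alemma}\label{witt}
Let $\xi\in H^1(L,\Z/p^r)=W_r(L)/(F-1)W_r(L)$.
\begin{enumerate}
\item[(i)] The class $\xi$ is ramified if and only if it has a reduced
representative.
\item[(ii)] Two reduced representatives $a,a'$ satisfy
$|Da-Da'|<|Da|$.
\item[(iii)] If $c\in\Omega$ and $|c\,Da|=1$, the reduction of $c\,Da$
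is killed by a power of the Cartier operator $\mathcal C$.
\end{enumerate}
\end{alemma}

\begin{proof}
If $a=(F-1)b$, then $|Da|=|Db|\le|b|\le\max(1,|a|^{1/p})$. Applied to
$a-a'$, this gives (ii). Applied over an unramified extension, it shows
that an unramified class has no reduced representative.

The field $L$ is the orthogonal sum of $L^p$ and
$L'=\bigoplus_{0<j<p}L^pT^j$. Treating one coordinate after another, we
write any $a$ as $Fb+a'$, with all $a'_i\in L'$ and with
$|Fb|,|a'|\le|a|$. Then $Da=Da'$. If $a'\ne0$, multiply it by the
Teichm\"uller lift of a constant so that it has norm $1$, and let
$\bar a$ be the reduction. Each $\bar a_i$ is zero or is not a $p$-th
power. If $i$ is the first index with $\bar a_i\ne0$, then
$\mathcal C^{r-1-i}(D\bar a)=d\bar a_i\ne0$. This proves (iii), and
shows that $|Da|=|a'|$.

If $a$ is not reduced, then $b+a'$ is an equivalent vector of norm at
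most $\max(1,|a|^{1/p})$. So a class with no reduced representative has
representatives of norm at most $1+\varepsilon$, for every
$\varepsilon>0$. Suppose that such a class is ramified. Let $L_\xi/L$ be
the corresponding extension, and let $\sigma$ be an element of order $p$
of its inertia group. By the stability theorem, $L_\xi$ has an
orthonormal basis over $L$. Hence there is $\rho<1$ with
$|\sigma f-f|\le\rho|f|$ for all $f\in L_\xi$. If $(F-1)\alpha=a$ in
$W_r(L_\xi)$, then $\sigma\alpha_{r-1}-\alpha_{r-1}\in\F_p^\times$. So
$1\le\rho|\alpha|\le\rho\max(1,|a|^{1/p})$ for every representative $a$,
a contradiction.
\end{proof}

\para{The depth}
Let $p^r$ be the order of the Sylow $p$-subgroups of $G$. Let
$x\in X^{\rm an}$ have type $2$, let $y$ lie above it, and let $I_y$ be
the inertia group, a cyclic $p$-group. If $I_y=1$ we put $\delta(x)=0$.
Otherwise, an embedding $I_y\subset\Z/p^r$ defines a ramified class over
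the field $L=\mathcal H(y)^{I_y}$, which is unramified and Galois over
$\mathcal H(x)$. Choose a reduced representative $a$ and put
$$
\delta(x)=\log|Da|>0 .
$$
Let $\omega$ be the reduction of $c\,Da$ as in Lemma~\ref{witt}(iii).

Changing the embedding multiplies the class by an integer prime to $p$.
By Lemma~\ref{witt}(ii), the number $\delta(x)$ is well defined, and the
Galois group of $L/\mathcal H(x)$ acts on $\omega$ by a character $\chi$
{\em with values in $\F_p^\times$}. So $\omega^{p-1}$ descends to $C_x$.
For $v\in C_x$ put $\sigma_v=1+\ord_v(\omega^{p-1})/(p-1)$. Since $C_x$
is a line,
\begin{equation}\label{sum}
\sum_v(\sigma_v-1)=-2 .
\end{equation}

\begin{alemma}\label{slope}
The function $\delta$ is affine on a segment starting at $x$ in any
direction $v$. If $\delta(x)>0$, its slope is $-\sigma_v$. If
$\delta(x)=0$, its slope is the last upper ramification break of
$C_y\to C_x$ at $v$, taken to be $0$ in the tame case.
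\end{alemma}

\begin{proof}
Let $J$ be the stabilizer of a direction at $y$ above $v$. It is the
decomposition group of all points in a small open segment in that
direction. Choose a Sylow $p$-subgroup $P$ of $G$ containing one of $J$.
Then $P$ contains the inertia groups of $y$ and of these points. So
$\delta$ can be computed from the class $\xi$ of the $\Z/p^r$-cover
$Y\to Z=Y/P$. Let $z$ and $w$ be the images in $Z$ of $y$ and of the
chosen direction. Put $e=[J:J\cap P]$. The map $C_z\to C_x$ is tamely
ramified of index $e$ at $w$, and $Z\to X$ multiplies lengths along $w$
by $e$.

For a rational differential $\theta$ on $Z$, with normalized reduction
$\bar\theta$ at $z$, the slope of $\log|\theta|$ along $w$ is
$-(1+\ord_w\bar\theta)$. To see this, write $\theta=f\,dT/T$, where $T$
lifts a uniformizer at $w$.

Suppose that $\delta(x)>0$. By density, $\xi$ is represented by a vector
$a$ of rational functions which is reduced at $z$. It remains reduced on
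a small segment. So $\delta=\log|Da|$ there, with slope $-e\sigma_v$ on
$Z$ and slope $-\sigma_v$ on $X$.

Suppose that $\delta(x)=0$. We can represent $\xi$ by a vector $a$ of
rational functions with $|a|\le1$ at $z$, such that each $\bar a_i$ is
regular at $w$ or has a pole of order prime to $p$. Let $j$ be the
maximum of $0$ and of the numbers $-p^{r-1-i}\ord_w\bar a_i$. It is the
last upper break of $C_y\to C_z$ at $w$ \cite{Br}, so $j/e$ is that of
$C_y\to C_x$. At small distance $t$ along $w$ we have $\log|a|\le jt$.
If $j=0$, this gives $\delta=0$. If $j>0$, the form $D\bar a$ has a pole
of order exactly $j+1$. Then $\log|Da|=jt$, so $a$ is reduced there and
$\delta=jt$.
\end{proof}

\begin{alemma}\label{disc}
If $\delta(x)>0$ and $v$ is a disc direction, then $\sigma_v\ge1$.
\end{alemma}

\begin{proof}
Suppose that $\sigma_v<1$. Choose a maximal half-open path $[x,x')$
descending into the disc, along which $\delta$ is positive with all
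slopes greater than $-1$. The cover splits near each point of type $1$
in the disc, so $x'$ has type $2$. Let $\infty$ be the direction at $x'$
pointing towards $x$, and let $\sigma<1$ be the slope of $\delta$ in
this direction.

If $\delta(x')>0$, then (\ref{sum}) gives
$\sum_{w\ne\infty}(\sigma_w-1)=\sigma-1<0$. So some $\sigma_w$ is less
than $1$ and the path can be prolonged. Therefore $\delta(x')=0$ and
$0<\sigma<1$.

For $y'$ above $x'$, the map $C_{y'}\to C_{x'}$ is then a Galois cover,
with group $\Gamma\ne1$ and last break $\sigma$ at $\infty$. It is
\'etale elsewhere. Indeed, the discriminant of the normalized model over
the closed disc defined by $x'$ is invertible on the disc and has
absolute value $1$ at $x'$, so it is a unit of the model. If $J$ is an
inertia group at $\infty$, the Riemann--Hurwitz formula gives
$$
2g(C_{y'})-2\le|\Gamma|\Bigl(-2+(1+\sigma)\bigl(1-\tfrac1{|J|}\bigr)\Bigr)
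<|\Gamma|\Bigl(-2+2\bigl(1-\tfrac1{|\Gamma|}\bigr)\Bigr)=-2 ,
$$
which is absurd.
\end{proof}

\para{Proof of \ref{degeneration}}
The vertical inertia groups are the groups $I_y$ above the vertices of
$\Sigma$. So it is enough to prove that $\delta$ vanishes on $\Sigma$.
It is continuous there by Lemma~\ref{slope}, and it vanishes near the
marked points because the cover is tame. Suppose that it attains a
positive maximum at $x\in\Sigma$. Then $\sigma_v\ge0$ for the directions
in $\Sigma$, of which there are at most three. For all other directions,
$\sigma_v\ge1$ by Lemma~\ref{disc}.

Let $C\to C_x$ be the cyclic cover defined by $\chi$. It is tame, and
$\omega$ is a differential on $C$. At a point of ramification index
$e_v$ above $v$, its order is $e_v\sigma_v-1$. So $\omega$ has at most
simple poles. Its residues vanish, since it is killed by a power of
$\mathcal C$. Hence $\omega$ is regular, and $\sigma_v>0$ for all $v$.

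Let $\omega'$ be a regular differential on $C$ with character
$\chi^{-1}$. The product $\omega\omega'$ is a quadratic differential on
the line $C_x$, of order greater than $\sigma_v-2$ at each $v$. It
therefore has at most three poles, all simple, so it is zero. Thus
$\omega'=0$. By Serre duality, the $\chi$-eigenspace of $H^1(C,\cO_C)$
vanishes.

Because $\chi$ takes values in $\F_p^\times$, the Cartier operator
preserves the $\chi$-eigenspace of differentials. The last non-zero form
$\mathcal C^j\omega$ is then regular and exact, with character $\chi$.
The sequence $0\to\cO_C\xrightarrow{F}\cO_C\to d\cO_C\to0$ embeds the
regular exact forms in $H^1(C,\cO_C)$, equivariantly and
$\F_p$-linearly. This gives a non-zero element of the
$\chi$-eigenspace, a contradiction. \qed

\end{document}
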